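\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\qf}[1]{\langle #1 \rangle}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks

\begin{document}

\title[Andrews-Gordon Generalization of Kanade-Russell]
{An Andrews-Gordon Generalization of the Kanade-Russell Identities Modulo Nine}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent
We show that the three symmetric Kanade-Russell identities modulo 9
are the first members of infinite families,
just as the Rogers-Ramanujan identities are the first Andrews-Gordon identities.
For every $k \geq 1$, we evaluate three evidently positive $2k$-fold series
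as infinite products with modulus $3k+6$,
and a fourth as a sum of two such products.
The proof is a Bailey chain for the root system $G_2$
with a new summation at each end.
It does not assume the case $k=1$.
\end{abstract}

\maketitle

\section{Introduction}
\label{secIntro}

In 2014, a computer search led Kanade and Russell to six conjectural partition identities,
four modulo 9 and two modulo 12 \cite{KR}.
The first three concern partitions with difference at least three at distance two
in which successive parts differing by at most one add up to a multiple of three.
Kur\c{s}ung\"{o}z \cite{K-KR} found double series generating these partitions,
and brought the three conjectures to the form
\begin{align}
\label{eqKR1}
 \sum_{N, M \geq 0} \frac{q^{N^2+3NM+3M^2}}{(q;q)_N (q^3;q^3)_M}
 & = \frac{1}{(q,q^3,q^6,q^8;q^9)_\infty}, \\
\label{eqKR2}
 \sum_{N, M \geq 0} \frac{q^{N^2+3NM+3M^2+N+3M}}{(q;q)_N (q^3;q^3)_M}
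 & = \frac{1}{(q^2,q^3,q^6,q^7;q^9)_\infty}, \\
\label{eqKR3}
 \sum_{N, M \geq 0} \frac{q^{N^2+3NM+3M^2+2N+3M}}{(q;q)_N (q^3;q^3)_M}
 & = \frac{1}{(q^3,q^4,q^5,q^6;q^9)_\infty}.
\end{align}
The two conjectures modulo 12 were settled in \cite{BJM}.
Tsuchioka \cite{Tsuchioka} related \eqref{eqKR1}-\eqref{eqKR3}
to the affine Lie algebra $D_4^{(3)}$.
In September of 2026, they were proved by Mizuno \cite{Mizuno} and, independently,
by Xia \cite{Xia}, who also proved the two asymmetric identities modulo 9.

The Rogers-Ramanujan identities belong to an infinite family,
the Andrews-Gordon identities \cite{Andrews-Gordon},
with one more summation index each time the modulus goes up by two.
To our knowledge, no such family has been found or conjectured for \eqref{eqKR1}-\eqref{eqKR3}.
The purpose of this paper is to state and prove one.

For $k \geq 1$ and $\eps, \delta \in \{0, 1\}$, let
\begin{align*}
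 F_k^{\eps, \delta}
 = \sum_{\substack{N_1 \geq \cdots \geq N_k \geq 0 \\ M_1 \geq \cdots \geq M_k \geq 0}}
 q^{-\delta N_1} \prod_{i=1}^k
 \frac{ q^{N_i^2 + 3 N_i M_{k+1-i} + 3 M_i^2 + \eps (2N_i + 3M_i)} }
   { (q;q)_{N_i - N_{i+1}} (q^3;q^3)_{M_i - M_{i+1}} },
\end{align*}
where $N_{k+1} = M_{k+1} = 0$.
The mixed term pairs the largest $N$ with the smallest $M$.
For positive integers $a, b, c$ with sum $m$, let
\begin{align*}
 \Pi(a,b,c) =
 \frac{ (q^a, q^{m-a}, q^b, q^{m-b}, q^c, q^{m-c}, q^m, q^m; q^m)_\infty }
   { (q;q)_\infty (q^3;q^3)_\infty }.
\end{align*}

\begin{theorem}
\label{thmMain}
 For every $k \geq 1$,
 \begin{align}
 \label{eqMain1}
  F_k^{0,0} & = \Pi(k+1, k+2, k+3), \\
 \label{eqMain2}
  F_k^{1,1} & = \Pi(1, 3, 3k+2), \\
 \label{eqMain3}
  F_k^{1,0} & = \Pi(1, 2, 3k+3), \\
 \label{eqMain4}
  F_k^{0,1} & = \Pi(k+1, k+2, k+3) + \Pi(k, k+2, k+4).
 \end{align}
\end{theorem}

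All these products have modulus $3k+6$.
For $k=1$, \eqref{eqMain1}-\eqref{eqMain3} are \eqref{eqKR1}-\eqref{eqKR3}.
For example, the next case of \eqref{eqMain1} is
\begin{align*}
 \sum \frac{ q^{N_1^2 + N_2^2 + 3N_1M_2 + 3N_2M_1 + 3M_1^2 + 3M_2^2} }
  { (q;q)_{N_1-N_2} (q;q)_{N_2} (q^3;q^3)_{M_1-M_2} (q^3;q^3)_{M_2} }
 = \frac{1}{(q,q^2,q^3,q^6,q^6,q^9,q^{10},q^{11};q^{12})_\infty},
\end{align*}
and both sides begin $1+q+2q^2+3q^3+4q^4+5q^5+9q^6+10q^7+14q^8+\cdots$.

At the end of \cite{K-KR}, it is asked whether Bailey pairs
can prove the Kanade-Russell conjectures.
Our proof is of this kind.
The series $F_k^{\eps,\delta}$ is a chain of $k$ equal steps,
like the Bailey chains in \cite{Andrews-Bailey, ASW}, but for the root system $G_2$.
We diagonalize the step and compute what the two ends of the chain contribute.

Section \ref{secDefns} introduces the step and its eigenvectors.
Section \ref{secSeven} proves a seven-term relation among the eigenvectors.
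In section \ref{secEnds}, this relation gives two summations, one for each end.
They are the main new ingredient.
Theorem \ref{thmMain} is proved in section \ref{secProof},
and \eqref{eqMain1} is restated for partitions in the short section \ref{secPtn}.
Section \ref{secConclusion} has comments and open problems.

\section{Definitions and Preliminary Results}
\label{secDefns}

Throughout, $Q = q^3$,
\begin{align*}
 (z;p)_n = \prod_{j=0}^{n-1} (1 - zp^j), \quad
 (z_1, \ldots, z_l; p)_n = \prod_{i=1}^l (z_i;p)_n, \quad
 \theta(z;p) = (z, p/z; p)_\infty,
\end{align*}
and $(p)_n = (p;p)_n$.
We will use $\theta(zp^{-j};p) = (-z)^j p^{-j(j+1)/2}\theta(z;p)$ for $j \in \mathbb{Z}$.
Let $\chi(r) = 0, 1, -1$ for $r \equiv 0, 1, 2 \pmod 3$, respectively,
and let $\psi(r) = \chi(r+1) - \chi(r-1)$.

Let $\Lambda = \{ \gamma \in \mathbb{Z}^3 : \gamma_1+\gamma_2+\gamma_3 = 0\}$,
with basis $\alpha_1 = (1,-1,0)$, $\alpha_2 = (-1,2,-1)$.
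The coordinates of $\gamma$ in this basis are
$N(\gamma) = \gamma_1 - \gamma_3$ and $M(\gamma) = -\gamma_3$.
Put
\begin{align*}
 \qf{\gamma} = \tfrac12 (\gamma_1^2+\gamma_2^2+\gamma_3^2)
 = N(\gamma)^2 - 3N(\gamma)M(\gamma) + 3M(\gamma)^2,
\end{align*}
and $\varphi = (1,0,-1) = 2\alpha_1+\alpha_2$.
We write $\beta \geq \gamma$ if $N(\beta) \geq N(\gamma)$ and $M(\beta) \geq M(\gamma)$.
For $\beta \geq 0$, put $(q)_\beta = (q)_{N(\beta)} (Q)_{M(\beta)}$.
The group $\mathcal{W} = S_3 \times \{\pm 1\}$ acts on $\Lambda$,
and each orbit has exactly one point in
\begin{align*}
 C = \{ r\alpha_1 - s\alpha_2 = (r+s, -r-2s, s) : r, s \geq 0 \}.
\end{align*}

The proof of Theorem \ref{thmMain} uses two classical results.
The first is Macdonald's identity for $A_2$ \cite{Macdonald-eta},
\begin{align}
\label{eqMacdonald}
 \sum_{\gamma \in \Lambda} \chi(N(\gamma)) \, p^{(\qf{\gamma}-1)/3} z^{-\gamma-\varphi}
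 = (p)_\infty^2 \, \theta(z_2/z_1;p)\,\theta(z_3/z_2;p)\,\theta(z_3/z_1;p),
\end{align}
where $z^\gamma = z_1^{\gamma_1} z_2^{\gamma_2} z_3^{\gamma_3}$.
The second is
\begin{align}
\label{eqCauchy}
 \sum_{j=0}^n \frac{ z^j p^{j^2 - \delta j} }{ (p)_{n-j} (p, pz; p)_j }
 = \frac{ (1 + z - zp^n)^\delta }{ (p, pz; p)_n } \qquad (\delta = 0, 1).
\end{align}
For $\delta = 0$, this is a limiting case of the $q$-Chu-Vandermonde sum \cite{GR}.
For $\delta = 1$, write $p^{-j} = 1 + p^{-j}(1-p^j)$ and use the case $\delta=0$ twice.

Let $u = (u_1,u_2,u_3)$, where $u_1, u_2$ are indeterminates and $u_1u_2u_3 = 1$.
We work in the field $\mathbb{F} = \mathbb{Q}(u_1,u_2)((q))$.
Convergence always refers to the order in $q$, denoted by $\ord$.
Whenever a point $\gamma \in \Lambda$ is under discussion, we write
\begin{align*}
 x = uq^\gamma = (u_1q^{\gamma_1}, u_2q^{\gamma_2}, u_3q^{\gamma_3}), \qquad
 a = x^{\alpha_1} = x_1/x_2, \qquad b = x^{\alpha_2} = x_2^3,
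\end{align*}
\begin{align*}
 g(\gamma) = u^\gamma q^{\qf{\gamma}}, \qquad
 h(\gamma) = \sum_{i \neq j} x_i/x_j.
\end{align*}
Thus $x_1x_2x_3 = 1$ and $g(\gamma+\nu)/g(\gamma) = x^\nu q^{\qf{\nu}}$.
The values $g(\gamma)$ are distinct.

\begin{defn}
\label{defPhi}
 For $\beta \geq \gamma$, define $U_{\beta\gamma}$ by $U_{\gamma\gamma} = 1$ and
 \begin{align}
 \label{eqU}
  g(\gamma) U_{\beta\gamma}
  = g(\beta) \sum_{\gamma \leq \beta' \leq \beta} \frac{U_{\beta'\gamma}}{(q)_{\beta-\beta'}}.
 \end{align}
 Put $e^\beta = \xi^{N(\beta)}\eta^{M(\beta)}$ and
 $\Phi_\gamma(\xi,\eta) = \sum_{\beta \geq \gamma} U_{\beta\gamma} e^\beta$.
\end{defn}

Up to notation, \eqref{eqU} is the fermionic recursion
of Feigin, Feigin, Jimbo, Miwa and Mukhin \cite{FFJMM} for $G_2$; see also \cite{BF}.
Solving it for $U_{\beta\gamma}$ produces the factor $g(\beta)/(g(\gamma)-g(\beta))$.
By induction,
\begin{align}
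\label{eqOrd}
 \ord U_{\beta\gamma} \geq \max(0, \qf{\beta} - \qf{\gamma}).
\end{align}
So $\Phi_\gamma$ converges for all non-zero $\xi, \eta \in \mathbb{F}$.
For any $f \in \mathbb{F}[[\xi,\eta]][\xi^{-1},\eta^{-1}]$ with this property, let
\begin{align*}
 \lambda_M(f) = [\eta^M] \frac{f(1,\eta)}{(\eta;Q)_\infty}, \qquad
 \rho_N(f) = [\xi^N] \frac{f(\xi,1)}{(\xi;q)_\infty}.
\end{align*}

\begin{defn}
\label{defOps}
 The operators $X, Y, G$ act termwise on $\mathbb{F}[[\xi,\eta]][\xi^{-1},\eta^{-1}]$ by
 \begin{align*}
  X e^\beta = (u_1/u_3) q^{N(\beta)} e^\beta, \qquad
  Y e^\beta = u_3^{-3} Q^{M(\beta)} e^\beta, \qquad
  G e^\beta = g(\beta) e^\beta.
 \end{align*}
 $K$ is multiplication by
 $1/((\xi;q)_\infty (\eta;Q)_\infty) = \sum_{\beta \geq 0} e^\beta/(q)_\beta$.
 The \emph{step} is $T = GK$.
\end{defn}

Now \eqref{eqU} says that $T\Phi_\gamma = g(\gamma)\Phi_\gamma$.
Every series has a unique expansion in the $\Phi_\gamma$ with $\gamma$ bounded below,
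and all our operators may be applied to such expansions term by term.
Regarding $\xi, \eta$ as multiplication operators,
we have $X\xi = q\xi X$, $Y\eta = Q\eta Y$, and
\begin{align}
\label{eqRules}
\begin{aligned}
 K^{-1}XK & = (1-\xi)X, \qquad & G^{-1}\xi G & = q^{-1}\xi X^{-2}Y, \\
 K^{-1}YK & = (1-\eta)Y, & G^{-1}\eta G & = Q^{-1}\eta X^{3}Y^{-2}.
\end{aligned}
\end{align}

\begin{prop}
\label{propSmall}
 Let $N = N(\gamma)$ and $M = M(\gamma)$.
 Then $\lambda_{j}(\Phi_\gamma) = 0$ for $j < M$, $\rho_j(\Phi_\gamma) = 0$ for $j<N$, and
 \begin{align*}
  \lambda_M(X^{-\delta}\Phi_\gamma) & = \frac{((1+a)x_3/x_1)^\delta}{(qa;q)_\infty}
   \qquad (\delta = 0,1), \\
  \rho_N(\Phi_\gamma) & = \frac{1}{(Qb;Q)_\infty}, \qquad
  \rho_{N+1}(\Phi_\gamma) = \frac{\rho_N(\Phi_\gamma)}{(1-q)(1-qa)(1-qab)}.
 \end{align*}
\end{prop}

\begin{proof}
 The vanishing is clear.
 For $\beta = \gamma + n\alpha_1 + m\alpha_2$, write
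 $U_{\beta\gamma} = a^n b^m q^{n^2-3nm+3m^2} J_{n,m}$,
 so that $J_{n,m}$ is the sum in \eqref{eqU}.
 By \eqref{eqCauchy}, the recursion is solved by
 \begin{align*}
  J_{n,0} = \frac{1}{(q,qa;q)_n}, \quad
  J_{0,m} = \frac{1}{(Q,Qb;Q)_m}, \quad
  J_{1,m} = \frac{(1-qabQ^m) J_{0,m}}{(1-q)(1-qa)(1-qab)}.
 \end{align*}
 For $J_{1,m}$, the check comes down to
 $(1-qa)(1-qab) + qa(1+b-bQ^m-qab) = 1-qabQ^m$.
 The value of $\lambda_M$ is now the limit $n \to \infty$ of \eqref{eqCauchy},
 and $\rho_{N+n}(\Phi_\gamma) = (Q)_\infty \lim_{m \to \infty} J_{n,m}$.
\end{proof}

The next operator is a $q$-Toda Hamiltonian (cf. \cite{FFJMM, BF}).
\begin{align*}
 H = {} & (1-\xi)X(1+Y^{-1}) + (1-\xi)(1-q\xi)X^2Y^{-1} \\
  & + (1-\eta)(X^{-1}+X^{-2})Y + X^{-1} - (1+q^{-1})\xi.
\end{align*}

\begin{prop}
\label{propH}
 $H\Phi_\gamma = h(\gamma)\Phi_\gamma$.
\end{prop}

\begin{proof}
 By \eqref{eqRules}, both $KHK^{-1}$ and $G^{-1}HG$ are equal to
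 \begin{align*}
  & X + (1-\xi/q)X^{-1}(1+Y) + (1-\xi/q)(1-\xi/q^2)X^{-2}Y \\
  & \qquad + (1-\eta/Q)(X+X^2)Y^{-1} - (1+q^{-1})\xi.
 \end{align*}
 So $H$ commutes with $T$, and $H\Phi_\gamma$ is a multiple of $\Phi_\gamma$.
 The lowest term of $He^\gamma$ is $h(\gamma)e^\gamma$.
\end{proof}

We will specialize $u$ to one of three loci:
the curve $u_3 = 1$, the curve $u_1 = u_3$, or the point $u = (1,1,1)$.
Call an element of $\mathbb{F}$ \emph{regular} on a locus
if none of its coefficients has a reduced denominator vanishing identically there.
Regular elements form a closed subring of $\mathbb{F}$,
on which restriction to the locus is a continuous homomorphism.

\begin{prop}
\label{propRegular}
 $U_{\beta\gamma}$ is regular
 \begin{enumerate}[(i)]
  \item on $u_3 = 1$, if $M(\beta) \leq 0$;
  \item on $u_1 = u_3$, if $N(\beta) \leq 0$;
  \item at $u = (1,1,1)$, if $\beta, \gamma \in C$ or $\beta, \gamma \in -C$.
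 \end{enumerate}
 Consequently, for $j \leq 0$,
 $\lambda_j(X^{-\delta}\Phi_\gamma)$ is regular on $u_3=1$
 and $\rho_j(\Phi_\gamma)$ is regular on $u_1=u_3$.
 They are regular at $(1,1,1)$ for $\gamma \in C$ and $\gamma \in -C$, respectively.
\end{prop}

\begin{proof}
 In each case, the restriction of $h$ to the locus is injective
 on the indicated half plane or quadrant.
 Indeed, the restricted $h(\gamma)$ determines
 $\gamma_1-\gamma_2$ and $\vert \gamma_3 \vert$ in (i),
 $\gamma_2$ and $\vert \gamma_1 - \gamma_3 \vert$ in (ii),
 and the multiset $\{r, r+3s, 2r+3s\}$ in (iii),
 where $\pm\gamma = r\alpha_1 - s\alpha_2$.
 The region contains all $\beta'$ with $\gamma \leq \beta' \leq \beta$.
 So $\prod_{\gamma < \beta' \leq \beta} (h(\beta') - h(\gamma))$
 does not vanish identically on the locus.

 Let $d$ be an irreducible factor, in $\mathbb{Q}[u_1^{\pm1}, u_2^{\pm1}, q^{\pm1}]$,
 of the reduced denominator of $U_{\beta\gamma}$.
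 Comparing coefficients in Proposition \ref{propH} shows that $d$ divides the above product.
 By \eqref{eqU}, $d$ also divides a binomial $1 - g(\beta')/g(\gamma)$.
 If this binomial involves $q$, its inverse is regular, and hence so is $1/d$.
 Otherwise $d$ is free of $q$, up to a unit.
 It does not vanish identically on the locus, so again $1/d$ is regular.

 The values of $\lambda_j$ and $\rho_j$ in the statement
 are convergent sums of regular multiples of such $U_{\beta\gamma}$.
\end{proof}

\section{A Seven-Term Relation}
\label{secSeven}

Let $E = \xi^{-2}\eta^{-1}$ and $E_j = T^j E T^{-j}$.
From \eqref{eqRules},
\begin{align}
\label{eqE}
\begin{aligned}
 E_{-2} & = q^{-2}E \big( (1-\xi)(1-q\xi)X^2 - \xi(1-\eta)Y \big), \quad
 & E_{-1} & = q^{-1}E(1-\xi)X, \\
 E_2 & = E (q^2X^{-2} - q\xi Y^{-1}), & E_1 & = qEX^{-1}.
\end{aligned}
\end{align}
For $i \neq j$, let $\nu_{ij} \in \Lambda$ have $i$th entry $1$ and $j$th entry $-1$.
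Let $S$ consist of these six vectors and $0$.
Put $y_\nu = x^\nu q^{\qf{\nu}}$ and $\Omega(y) = \prod_{\nu \in S}(y-y_\nu)$, and let
\begin{align*}
 V_\nu & = \frac{(q+y_\nu)y_\nu^5}{\Omega'(y_\nu)} \qquad (\nu \in S), \\
 D(\gamma) & = (qx_1/x_2, qx_2/x_3, qx_1/x_3; q)_\infty \,
  (Qx_1^3, Qx_2^3, Qx_3^{-3}; Q)_\infty.
\end{align*}
We shorten the subscript $\nu_{ij}$ to $ij$.
If $\{i,l,j\} = \{1,2,3\}$, then $y_{ij} = qx_i/x_j$ and
\begin{align}
\label{eqW}
 W_{ij} := (1-y_{ij}^{-1})V_{ij}
 = \frac{1}{(1-x_j/x_i)(1-x_l/x_i)(1-x_j/x_l)(1-x_i^{-3})(1-x_j^3)}.
\end{align}

The following theorem is a form of the known duality between $q$-Toda operators
and Macdonald's operators at $t=0$ \cite{Macdonald-poly, Cherednik}.
Conjugates like $E_j$ are used in this way by Di Francesco and Kedem \cite{DFK}
for the classical root systems.
We need exact coefficients, so we give a direct proof.

\begin{theorem}
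\label{thmSeven}
 Let $\Psi_\gamma = D(\gamma)\Phi_\gamma$.
 For all $\gamma \in \Lambda$ and $j \in \mathbb{Z}$,
 \begin{align}
 \label{eqSeven}
  E_j \Psi_\gamma = \sum_{\nu \in S} V_\nu \, y_\nu^j \, \Psi_{\gamma+\nu}.
 \end{align}
\end{theorem}

\begin{proof}
 Expand $E\Phi_\gamma = \sum_{\nu \geq -\varphi} c_\nu \Phi_{\gamma+\nu}$,
 where $c_{-\varphi} = 1$.
 Then $E_j\Phi_\gamma = \sum c_\nu y_\nu^j \Phi_{\gamma+\nu}$.
 We first show that only $\nu \in S$ occur.
 This rests on the identity
 \begin{align}
 \label{eqFour}
  H(qE_0+E_1) - (E_0+qE_1)H = (q-1)(E_2-E_{-1}) + (q^2-q^{-1})(E_1-E_0).
 \end{align}
 To verify it, cancel $E$ on the left.
 The left hand side becomes $qH^*(1+X^{-1}) - (1+q^2X^{-1})H$,
 where $H^*$ is $H$ with $X, Y$ replaced by $q^{-2}X, q^{-3}Y$.
 When $\xi$ and $\eta$ are moved to the left, the terms with $\eta$ and $\xi^2$ cancel.
 What remains is
 \begin{align*}
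  (q-1)\xi(q^{-1}X - qY^{-1}) + (q-1)(q^2X^{-2} - q^{-1}X) + (q^2-q^{-1})(qX^{-1}-1),
 \end{align*}
 in agreement with \eqref{eqE}.

 Write $h = h(\gamma)$, $h_\nu = h(\gamma+\nu)$, and
 \begin{align*}
  R(y) = (1+qy)h + (q-1)(y^2-y^{-1}) + (q^2-q^{-1})(y-1).
 \end{align*}
 Applying \eqref{eqFour} to $\Phi_\gamma$ shows that $c_\nu \neq 0$ implies
 \begin{align}
 \label{eqhR}
  (q+y_\nu)h_\nu = R(y_\nu).
 \end{align}
 If $\nu \neq 0$, the monomial $u^{2\nu}$ in $y_\nu^2$
 can only be matched by some $u^{\nu+\nu_{ij}}$.
 So $\nu \in S$.
 Conversely, \eqref{eqhR} holds for all $\nu \in S$.
 This is obvious for $\nu=0$.
 It holds for $\nu = -\varphi$ because $c_{-\varphi} = 1$,
 and for the other $\nu_{ij}$ by permuting $x_1, x_2, x_3$.

 Next, we find the $c_\nu$.
 Write $A \equiv B$ if $(Af)(1,1) = (Bf)(1,1)$ for all everywhere convergent $f$.
 We have $H \equiv X^{-1} - 1 - q^{-1}$ and
 \begin{align*}
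  X^{-1}H \equiv X^{-2} + (1-q^{-1})(1+Y^{-1}) - q^{-1}(1+q^{-1})X^{-1}.
 \end{align*}
 By \eqref{eqE}, $E_{-1} \equiv E_{-2} \equiv X^{-1}E_{-2} \equiv 0$, and
 \begin{align*}
  X^{-1}E_{-1} \equiv q-1, \quad
  X^{-2}E_{-2} \equiv (q^2-1)(1-q^{-1}), \quad
  Y^{-1}E_{-2} \equiv q^{-2}-q.
 \end{align*}
 Let $Z(\gamma) = \Phi_\gamma(1,1)$.
 Apply $E_1$, $E_0$, $E_{-1}$, $E_{-2}$, $HE_{-1}$, $HE_{-2}$ and $H^2E_{-2}$ to $\Phi_\gamma$,
 and evaluate at $(1,1)$.
 The numbers $z_\nu = c_\nu Z(\gamma+\nu)$ satisfy seven linear equations:
 \begin{align}
 \label{eqMoments}
 \begin{aligned}
  & \sum_{\nu \in S} z_\nu \big( y_\nu,\ 1,\ y_\nu^{-1},\ y_\nu^{-2},\
   h_\nu y_\nu^{-1},\ h_\nu y_\nu^{-2},\ h_\nu^2 y_\nu^{-2} \big) \\
  & \qquad = Z(\gamma) \big( qh+q+1,\ 1,\ 0,\ 0,\ q-1,\ 0,\ (q-1)^2(1-q^{-2}-q^{-3}) \big).
 \end{aligned}
 \end{align}

 We claim that $z_\nu = Z(\gamma)V_\nu$ is the only solution.
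 Recall that $\sum_\nu y_\nu^n/\Omega'(y_\nu)$ is $0$ for $0 \leq n \leq 5$,
 is $1$ for $n=6$, and is $\sum_\nu y_\nu = qh+1$ for $n = 7$.
 With \eqref{eqhR}, this verifies the first six equations.
 For the last one, note that
 \begin{align*}
  R(-q) = (1-q^2)(h+2), \quad \Omega(-q) = -q^6(1+q)(h+2)^2, \quad \Omega(0) = -q^6.
 \end{align*}
 The residue theorem for $y^3R(y)^2/((q+y)\Omega(y))$ gives
 \begin{align*}
  \sum_\nu V_\nu h_\nu^2 y_\nu^{-2} = (q-1)^2 - q^{-3}(q-1)^2(1+q),
 \end{align*}
 as required.
 For uniqueness, view the first six entries on the left of \eqref{eqMoments}
 as functions of $y = y_\nu$.
 Since $R(-q) \neq 0$, they span the same space as $y^n/(q+y)$, $-3 \leq n \leq 2$.
 So two solutions differ by a multiple of $(V_\nu y_\nu^{-2})_{\nu \in S}$.
 The multiple is zero by the seventh equation, because the residue theorem also gives
 \begin{align*}
  \sum_\nu V_\nu h_\nu^2 y_\nu^{-4} = (q-1)^2(q^{-7}-q^{-5}-q^{-4}) \neq 0.
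 \end{align*}

 Thus $c_\nu Z(\gamma+\nu) = V_\nu Z(\gamma)$,
 and it remains to show that $D(\gamma)Z(\gamma) = 1$.
 The case $\nu = -\varphi$ gives $Z(\gamma-\varphi) = V_{31}Z(\gamma)$,
 while $D(\gamma) = V_{31}D(\gamma-\varphi)$ by \eqref{eqW}.
 Hence $D(\gamma)Z(\gamma) = D(\gamma+n\varphi)Z(\gamma+n\varphi)$ for all $n$.
 Let $n \to \infty$.
 The value of $b$ does not change, and $D(\gamma+n\varphi) \to (Qb;Q)_\infty$.
 By \eqref{eqOrd}, the term of $Z(\gamma+n\varphi)$ with index $\gamma+n\varphi+\mu$
 has order at least $nN(\mu) - \qf{\gamma}$.
 Only the terms with $N(\mu) = 0$ survive,
 and they add up to $1/(Qb;Q)_\infty$ by Proposition \ref{propSmall}.
\end{proof}

We will need some sums of the coefficients in \eqref{eqSeven}.
Let
\begin{align*}
 \Delta = \prod_{i<j} (x_i-x_j), \qquad
 P = \prod_i (1-x_i^3), \qquad
 \pi(\gamma) = \prod_i (1-x_i) = \sum_i (x_i^{-1} - x_i),
\end{align*}
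\begin{align*}
 \sigma_0 = \sum_i (x_i + x_i^{-1}), \qquad
 \sigma_1 = \sigma_0 + \sum_i (x_i^2 + x_i^{-2}).
\end{align*}
With $[n_1,n_2,n_3] = \det(x_i^{n_j})/\Delta$, we have
\begin{align}
\label{eqSigma}
 \sigma_\delta = [3+\delta, 1, 0] + [3+\delta, 2+\delta, 0],
\end{align}
and the two terms are exchanged by $x \mapsto x^{-1}$.

\begin{prop}
\label{propSums}
 For $n = 1, 2, 3, 4$, respectively,
 \begin{align}
 \label{eqSumA}
  \frac{q^n P}{1-q} \sum_{\nu \in S} V_\nu y_\nu^{-n} \pi(\gamma+\nu)
  = \sigma_1, \ \sigma_0, \ 0, \ -\sigma_0.
 \end{align}
 For any $r \in \mathbb{Z}$ and $n = 1, 2, 3$, respectively,
 \begin{align}
 \label{eqSumB}
  q^n \sum_{i \neq j} W_{ij} y_{ij}^{-n} \chi(r - N(\nu_{ij}))
  = \psi(r)/\Delta, \ 0, \ 0.
 \end{align}
\end{prop}

\begin{proof}
 By \eqref{eqW}, $W_{ij} = \pm x_i^5(x_l^4-x_l)/(\Delta P)$,
 with the sign of the permutation $(i,l,j)$.
 We have $\sum_\nu V_\nu y_\nu^{-n} = 0$ for $1 \leq n \leq 5$, and
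 \begin{align*}
  \pi(\gamma+\nu_{ij}) - \pi(\gamma) = (1-q)(1-y_{ij}^{-1})(x_i - x_j^{-1}).
 \end{align*}
 So the left hand side of \eqref{eqSumA} is
 \begin{align*}
  [6-n,4,n] - [6-n,1,n] - [5-n,4,n-1] + [5-n,1,n-1].
 \end{align*}
 Brackets with a repeated entry vanish, and adding $(1,1,1)$ does not change a bracket.
 Now \eqref{eqSigma} gives \eqref{eqSumA}.

 The sum of $x_i^{5-n}(x_l^4-x_l)x_j^n$ over the cyclic shifts of $(i,l,j)$
 is $P$ for $n = 1$, and $0$ for $n = 2, 3$.
 Also, $N(\nu_{ij}) \equiv -1$ or $1 \pmod 3$
 according as $(i,l,j)$ is even or odd.
 This gives \eqref{eqSumB}.
\end{proof}

\section{The Two Ends of the Chain}
\label{secEnds}

We now evaluate $\lambda_0$, $\rho_0$ and $\rho_{-1}$ on the eigenvectors.
Each summation holds on one of our two curves, so it has one free parameter.

\begin{theorem}
\label{thmLeft}
 Let $t = u_3^{-3}$ and $\gamma_3 \geq 1$.
 On the curve $u = (w, w^{-1}, 1)$,
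 \begin{align*}
  \frac{D(\gamma)}{1-t} \, \lambda_0(X^{-\delta}\Phi_\gamma)
  = \frac{\kappa \, \sigma_\delta}{g(\gamma)^2 P} \qquad (\delta = 0, 1),
 \end{align*}
 where $\kappa = w^2 (Q)_\infty \theta(w^{-1};q)\theta(w^{-3};Q)$.
\end{theorem}

Here, $1-t$ is one of the factors of $D(\gamma)$, and it is cancelled before restricting.

\begin{proof}
 Let $L(\gamma)$ be the restriction of $\lambda_{-1}(\Psi_\gamma)/(1-t)$ to the curve.
 It exists for $\gamma_3 \geq 1$ by Proposition \ref{propRegular},
 and it is zero for $\gamma_3 = 0$.
 We will show that
 \begin{align}
 \label{eqL}
  L(\gamma) = \frac{q^2 \kappa \, \pi(\gamma)}{(1-q) g(\gamma)^2} \qquad (\gamma_3 \geq 0).
 \end{align}
 Both sides vanish for $\gamma_3 = 0$.
 For $\gamma = (j,-j-1,1)$, we have $x_1 = wq^j$, $qx_2 = 1/x_1$, $x_3=q$,
 and $g(\gamma) = w^{2j+1}q^{j^2+j+1}$.
 By Proposition \ref{propSmall},
 \begin{align*}
  L(\gamma) & = (x_1,x_2;q)_\infty (Qx_1^3, Qx_2^3, Q; Q)_\infty \\
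  & = (1-x_1)(1-x_2) (Q)_\infty \theta(x_1^{-1};q)\theta(x_1^{-3};Q) \\
  & = (1-x_1)(1-x_2) w^{-4j-2} q^{-2j^2-2j} \kappa,
 \end{align*}
 which is \eqref{eqL}.

 By \eqref{eqE},
 \begin{align}
 \label{eqLambdaE}
  \lambda_{-1}E_1 = q\lambda_0X^{-1}, \quad
  \lambda_{-1}E_0 = \lambda_0, \quad
  \lambda_{-1}E_{-1} = 0, \quad
  \lambda_{-1}E_{-2} = -q^{-2}t\lambda_0.
 \end{align}
 So $\lambda_{-1}$ annihilates $E_{-1}\Psi_\gamma$ and $(q^2E_{-2}+tE_0)\Psi_\gamma$.
 For $\gamma_3 \geq 1$, all $V_\nu$ are regular on the curve.
 Theorem \ref{thmSeven} gives
 \begin{align*}
  \sum_{\nu \in S} V_\nu y_\nu^{-1} L(\gamma+\nu) = 0, \qquad
  \sum_{\nu \in S} V_\nu (q^2y_\nu^{-2}+1) L(\gamma+\nu) = 0.
 \end{align*}
 By \eqref{eqSumA}, the right hand side of \eqref{eqL} satisfies the same two equations.
 Only $\nu_{31}$ and $\nu_{32}$ increase $\gamma_3$.
 The determinant of their coefficients is
 \begin{align*}
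  V_{31}V_{32} (y_{31}^{-1} - y_{32}^{-1})(1 - x_3^{-3}) \neq 0.
 \end{align*}
 So \eqref{eqL} follows by induction on $\gamma_3$.

 Finally, apply the first two relations in \eqref{eqLambdaE} to $\Psi_\gamma$.
 Theorem \ref{thmSeven}, \eqref{eqL},
 and the cases $n = 1, 2$ of \eqref{eqSumA} give the result.
\end{proof}

\begin{theorem}
\label{thmRight}
 Let $t = u_1/u_3$ and $r = -N(\gamma) \geq 1$.
 On the curve $u = (w, w^{-2}, w)$,
 \begin{align*}
  \frac{D(\gamma)}{1-t} \, \rho_{-1}(\Phi_\gamma) = -\frac{q\kappa' \chi(r)}{g(\gamma)^2},
  \qquad
  \frac{D(\gamma)}{1-t} \, \rho_{0}(\Phi_\gamma) = \frac{\kappa' \psi(r)}{g(\gamma)^2 \Delta},
 \end{align*}
 where $v = w^3$ and $\kappa' = v (q)_\infty \theta(v^{-1};q)\theta(v^{-1};Q)$.
\end{theorem}

\begin{proof}
 Again, $1-t$ is a factor of $D(\gamma)$.
 Let $L'(\gamma)$ be the restriction of $\rho_{-1}(\Psi_\gamma)/(1-t)$ to the curve.
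 It exists for $r \geq 1$ by Proposition \ref{propRegular}, and it is zero for $r \leq 0$.
 On the curve, $a^2b = q^{-r}$.

 If $r = 1$, then $\gamma = (j, -2j-1, j+1)$, $a = vq^{3j+1}$,
 and $g(\gamma) = v^{2j+1}q^{3j^2+3j+1}$.
 By Proposition \ref{propSmall},
 \begin{align*}
  L'(\gamma) = (q)_\infty \theta(1/a;q)\theta(q/a;Q) = -v^{-4j-2}q^{-6j^2-6j-1}\kappa'.
 \end{align*}
 If $r = 2$, then $\gamma = (j-1,-2j,j+1)$, $a = vq^{3j-1}$,
 $g(\gamma) = v^{2j}q^{3j^2+1}$, and
 \begin{align*}
  L'(\gamma) = -q^{-1}(q)_\infty \theta(1/a;q)\theta(1/(qa);Q) = v^{-4j}q^{-6j^2-1}\kappa'.
 \end{align*}
 So the first formula holds for $r = 1, 2$.

 By \eqref{eqE},
 \begin{align}
 \label{eqRhoE}
  \rho_{-1}E_{-j} = t^j\rho_1 \quad (j = 0,1,2), \qquad
  \rho_{-1}E_1 = t^{-1}(\rho_1 - \rho_0).
 \end{align}
 Hence $\rho_{-1}(E_{-2} - (1+t)E_{-1} + tE_0) = 0$.
 We apply this to $\Psi_\gamma$ and use Theorem \ref{thmSeven}.
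 The term $\nu=0$ drops out before $u$ is specialized.
 For $r \geq 1$, the $W_{ij}$ are regular on the curve, so
 \begin{align*}
  \sum_{i \neq j} W_{ij}(1-y_{ij}^{-1}) L'(\gamma+\nu_{ij}) = 0.
 \end{align*}
 The term $\nu_{31}$ raises $r$ by two, and its coefficient is not zero.
 The other terms raise $r$ by at most one.
 By \eqref{eqSumB}, $-q\kappa'\chi(r)/g(\gamma)^2$ satisfies the same recursion,
 and it agrees with $L'$ for $r = 0, 1, 2$.
 The value $r=-1$ is reached only from $r = 1$ by $\nu_{13}$.
 In that case $y_{13} = 1$, and the coefficient vanishes.
 The first formula follows by induction on $r$.

 For $r = 1$, we have $q\Delta = (1-q)(1-qa)(1-qab)$,
 so the second formula follows from the first and Proposition \ref{propSmall}.
 For $r \geq 2$, all $V_\nu$ are regular on the curve.
 By \eqref{eqRhoE}, $\rho_0 = \rho_{-1}(E_0 - tE_1)$.
 So the left hand side of the second formula is
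 \begin{align*}
  -\sum_{i \neq j} W_{ij} y_{ij} L'(\gamma+\nu_{ij})
  = \frac{q\kappa'}{g(\gamma)^2} \sum_{i \neq j} W_{ij} y_{ij}^{-1} \chi(r - N(\nu_{ij})),
 \end{align*}
 and \eqref{eqSumB} finishes the proof.
\end{proof}

From here on, $u = (1,1,1)$ unless we say otherwise.
For $\gamma \in C$, let
\begin{align*}
 A_\delta(\gamma) = \lambda_0(X^{-\delta}\Phi_\gamma), \qquad
 B_\eps(\gamma) = \rho_{-\eps}(\Phi_{-\gamma}).
\end{align*}
These are defined by Proposition \ref{propRegular}.
The functions $\Delta$, $P$, $\sigma_\delta$ are evaluated at $x = q^\gamma$, and
\begin{align*}
 \tau_0 = \psi(N(\gamma)), \qquad \tau_1 = q\chi(N(\gamma))\Delta.
\end{align*}

\begin{theorem}
\label{thmProduct}
 For $\gamma \in C$ and $\eps, \delta \in \{0,1\}$,
 \begin{align*}
  A_\delta(\gamma) B_\eps(\gamma)
  = \frac{\vert \mathcal{W}\gamma \vert}{12} \cdot
   \frac{q^{2\qf{\gamma}} \sigma_\delta \tau_\eps}{(q)_\infty (Q)_\infty}.
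 \end{align*}
\end{theorem}

\begin{proof}
 Let $\gamma = (r+s,-r-2s,s)$. Then
 \begin{align*}
  \Delta & = q^{-2r-3s}(1-q^r)(1-q^{r+3s})(1-q^{2r+3s}), \\
  P & = -Q^{-r-2s}(1-Q^s)(1-Q^{r+s})(1-Q^{r+2s}).
 \end{align*}
 Let $D^\circ$ be the product $D$ with its vanishing factors deleted.
 Besides $1-t$, the factors that vanish at $w=1$ are
 $1-w^{-1}$ and $1-w^{-3}$ in Theorem \ref{thmLeft} for $\gamma$,
 and $1-v$ twice in Theorem \ref{thmRight} for $-\gamma$.
 We cancel them against $\kappa$ and $\kappa'$, and set $w=1$.
 Since $\Delta$ changes sign under $x \mapsto x^{-1}$, we get
 \begin{align}
 \label{eqA}
  D^\circ(\gamma) A_\delta(\gamma)
  & = (q)_\infty^2 (Q)_\infty^3 \, q^{-2\qf{\gamma}} \sigma_\delta / P && (s \geq 1), \\
 \label{eqB}
  D^\circ(-\gamma) B_\eps(\gamma)
  & = -(q)_\infty^3 (Q)_\infty^2 \, q^{-2\qf{\gamma}} \tau_\eps / \Delta && (r \geq 1).
 \end{align}
 For $n \geq 1$, the product $(p^{1+n},p^{1-n};p)_\infty$ with its vanishing factor deleted is
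 \begin{align*}
  \{n\}_p = (-1)^{n-1} p^{-n(n-1)/2} (p)_\infty^2/(1-p^n).
 \end{align*}
 There are four cases.

 If $r, s \geq 1$, then $\vert \mathcal{W}\gamma \vert = 12$ and
 \begin{align*}
  D^\circ(\gamma)D^\circ(-\gamma)
  & = \{r\}_q\{r+3s\}_q\{2r+3s\}_q\{s\}_Q\{r+s\}_Q\{r+2s\}_Q \\
  & = -(q)_\infty^6 (Q)_\infty^6 \, q^{-6\qf{\gamma}}/(\Delta P).
 \end{align*}
 We multiply \eqref{eqA} by \eqref{eqB} and divide by this.

 If $r \geq 1$ and $s = 0$, then $\vert \mathcal{W}\gamma \vert = 6$.
 Here $\sigma_\delta = 2(1+q^r+q^{-r})(q^r+q^{-r})^\delta$,
 and $A_\delta(\gamma) = (q^r+q^{-r})^\delta/(q^{2r+1};q)_\infty$
 by Proposition \ref{propSmall}.
 So
 \begin{align*}
  \frac{A_\delta(\gamma)}{D^\circ(-\gamma)}
  = \frac{(q^r+q^{-r})^\delta}{\{r\}_q\{2r\}_q\{r\}_Q (Q)_\infty}
  = -\frac{q^{4\qf{\gamma}}\Delta\sigma_\delta}{2(q)_\infty^4(Q)_\infty^3},
 \end{align*}
 and we multiply by \eqref{eqB}.

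 If $r = 0$, then $B_1(\gamma) = \tau_1 = 0$, so we may take $\eps=0$, and $\tau_0 = 2$.
 For $s \geq 1$, we have $\vert \mathcal{W}\gamma \vert = 6$
 and $B_0(\gamma) = 1/(Q^{2s+1};Q)_\infty$.
 So
 \begin{align*}
  \frac{B_0(\gamma)}{D^\circ(\gamma)}
  = \frac{1}{\{3s\}_q\{s\}_Q\{2s\}_Q (q)_\infty}
  = \frac{q^{4\qf{\gamma}}P}{(q)_\infty^3(Q)_\infty^4},
 \end{align*}
 and we multiply by \eqref{eqA}.

 Finally, if $\gamma = 0$, then $A_\delta = 2^\delta/(q)_\infty$, $B_0 = 1/(Q)_\infty$,
 and $\sigma_\delta\tau_0 = 12 \cdot 2^\delta$.
\end{proof}

{\bf Example: }
For $\gamma = \alpha_1$, Proposition \ref{propSmall} gives
$A_0 B_1 = 1/((q^3;q)_\infty (q^6;q^3)_\infty)$.
Here $\sigma_0 = 2(1+q+q^{-1})$ and $\tau_1 = q^{-1}(1-q)^2(1-q^2)$.
As expected, Theorem \ref{thmProduct} gives
$(1-q)(1-q^2)(1-q^3)/((q)_\infty(Q)_\infty)$.

\section{The Identities Modulo $3k+6$}
\label{secProof}

\begin{theorem}
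\label{thmChain}
 For $k \geq 1$ and $\eps, \delta \in \{0,1\}$,
 \begin{align*}
  q^{(k-\delta)\eps} F_k^{\eps,\delta}
  = \sum_{\gamma \in C} q^{k\qf{\gamma}} A_\delta(\gamma) B_\eps(\gamma).
 \end{align*}
\end{theorem}

\begin{proof}
 Let $u$ be generic for the moment.
 Regard $G$, $K$ and $U = (U_{\beta\gamma})$ as triangular matrices indexed by $\Lambda$.
 Intervals in $\Lambda$ are finite, so such matrices can be multiplied.
 Let $U'_{\gamma\beta}$ be $U_{-\beta,-\gamma}$ with $u$ replaced by $u^{-1}$.
 By \eqref{eqU},
 \begin{align*}
  GKU = UG, \qquad U'KG = GU'.
 \end{align*}
 So $U'KU$ commutes with $G$, whose diagonal entries are distinct.
 Being unitriangular, $U'KU$ is the identity.
 Therefore $(GK)^k = UG^kU'K$, that is,
 \begin{align}
 \label{eqSpectral}
  \big( (GK)^{k-1}G \big)_{\beta\beta'}
  = \sum_{\beta' \leq \gamma \leq \beta} U_{\beta\gamma} \, g(\gamma)^k \, U'_{\gamma\beta'}.
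 \end{align}

 Take $\beta \geq \beta'$ with $M(\beta) \leq 0$ and $N(\beta') \geq \eps$.
 Then $\beta, \gamma, \beta' \in C$,
 and Proposition \ref{propRegular} allows us to set $u = (1,1,1)$.
 We multiply \eqref{eqSpectral} by
 \begin{align*}
  \frac{q^{-\delta N(\beta)}}{(Q)_{-M(\beta)} (q)_{N(\beta')-\eps}},
 \end{align*}
 and sum over all such $\beta$ and $\beta'$.

 The left hand side becomes a sum over chains
 $\beta = \beta^{(1)} \geq \cdots \geq \beta^{(k)} = \beta'$.
 Write $\beta^{(i)} = (N_i+\eps)\alpha_1 - M_{k+1-i}\alpha_2$.
 The $N_i$ and $M_i$ have the ranges and the denominators in $F_k^{\eps,\delta}$, and
 \begin{align*}
  \qf{\beta^{(i)}} = N_i^2 + 3N_iM_{k+1-i} + 3M_{k+1-i}^2 + \eps(2N_i + 3M_{k+1-i} + 1).
 \end{align*}
 So this side is $q^{(k-\delta)\eps}F_k^{\eps,\delta}$.

 On the right hand side, let $\mu = \max(\qf{\beta}, \qf{\gamma}, \qf{\beta'})$.
 By \eqref{eqOrd}, the term with indices $\beta, \gamma, \beta'$ has order at least
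 $\mu - N(\beta) \geq \mu - \sqrt{\mu}$.
 So the triple sum converges, and we may sum over $\beta$ and $\beta'$ first.
 These two sums are $A_\delta(\gamma)$ and $B_\eps(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
 Let $n = k+2$ and $p = q^{3n}$.
 On $\Lambda$, we have
 $\gamma_1-\gamma_3 \equiv \gamma_2-\gamma_1 \equiv \gamma_3-\gamma_2 \pmod 3$.
 So $N(\gamma)$ changes sign modulo 3 under a transposition,
 and under $\gamma \mapsto -\gamma$.
 $\Delta$ changes sign under the same maps.
 Hence $\tau_0$ and $\tau_1$, like $\sigma_\delta$, are $\mathcal{W}$-invariant.
 Theorems \ref{thmProduct} and \ref{thmChain} give
 \begin{align}
 \label{eqTheta}
  q^{(k-\delta)\eps} (q)_\infty (Q)_\infty F_k^{\eps,\delta}
  = \frac{1}{12} \sum_{\gamma \in \Lambda} q^{n\qf{\gamma}} \sigma_\delta \tau_\eps.
 \end{align}

 Let $\eps = 1$.
 By \eqref{eqSigma}, $\sigma_\delta\Delta$ is a signed sum of twelve monomials
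 forming one $\mathcal{W}$-orbit.
 They contribute equally, so the right hand side of \eqref{eqTheta} is
 \begin{align*}
  q \sum_{\gamma \in \Lambda} \chi(N(\gamma)) \,
   q^{n\qf{\gamma} + (3+\delta)\gamma_1 + \gamma_2}
  = q^{k-\delta} (p)_\infty^2 \, \theta(q^{2+\delta};p)\theta(q;p)\theta(q^{3+\delta};p).
 \end{align*}
 We used \eqref{eqMacdonald} with $z = (q^{-3-\delta}, q^{-1}, 1)$.
 This proves \eqref{eqMain2} and \eqref{eqMain3}.

 Let $\eps = 0$.
 In \eqref{eqMacdonald}, take $z = (q^{c-n}, 1, q^n)$ with $c = 1$ or $2$,
 and replace $\gamma$ by $\gamma-\varphi$.
 We obtain
 \begin{align*}
  (q)_\infty (Q)_\infty \Pi(n-c,n,n+c)
  & = \sum_{\gamma \in \Lambda} \chi(N(\gamma)+1) \, q^{n\qf{\gamma} - c\gamma_1} \\
  & = \frac{1}{12} \sum_{\gamma \in \Lambda} \psi(N(\gamma)) \, q^{n\qf{\gamma}}
   \sum_{i=1}^3 (q^{c\gamma_i} + q^{-c\gamma_i}).
 \end{align*}
 In the last step, we averaged first over the exchange of $\gamma_2$ and $\gamma_3$,
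 and then over $\mathcal{W}$.
 By \eqref{eqTheta}, the case $c=1$ is \eqref{eqMain1}.
 The sum of the cases $c = 1$ and $c=2$ is \eqref{eqMain4}.
\end{proof}

\section{A Partition Version of the First Identity}
\label{secPtn}

Let $\mathcal{G}_k$ be the set of partitions with difference at least two at distance $k$.
In the Gordon marking of a partition, the parts are taken in increasing order.
Each receives the least positive mark not yet given to a part differing from it by at most one.
Let $n_i(\mu)$ be the number of $i$-marked parts of $\mu$.
Kur\c{s}ung\"{o}z \cite{K-Parity} showed that the partitions in $\mathcal{G}_k$
use no marks greater than $k$,
and that those with $n_i = N_i$ for all $i$ are generated by
$\prod_{i=1}^k q^{N_i^2}/(q)_{N_i-N_{i+1}}$.
So \eqref{eqMain1} can be read as follows.

\begin{cor}
\label{corPtn}
 Let $\{a,b,c\} = \{k+1,k+2,k+3\}$, where $3$ divides $a$.
 The number of pairs $\mu, \mu' \in \mathcal{G}_k$ with
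 \begin{align*}
  \vert \mu \vert + 3\vert \mu' \vert + 3\sum_{i=1}^k n_i(\mu) \, n_{k+1-i}(\mu') = n
 \end{align*}
 equals the number of partitions of $n$
 into black parts $\not\equiv 0, \pm b, \pm c \pmod{3k+6}$
 and red parts which are multiples of three and $\not\equiv 0, \pm a \pmod{3k+6}$.
\end{cor}

{\bf Example: }
Let $k = 2$ and $n = 6$.
With $\mu'$ empty, $\mu$ is one of
\begin{align*}
 6, \quad 1+5, \quad 2+4, \quad 3+3, \quad 1+1+4, \quad 1+2+3.
\end{align*}
The other pairs $(\mu,\mu')$ are $(3, 1)$, $(\emptyset, 2)$ and $(\emptyset, 1+1)$.
On the other side, there are seven partitions into black parts $1, 2, 3$,
a black $6$, and a red $6$.
Both counts are nine.

\section{Comments and Further Work}
\label{secConclusion}

Two earlier works suggested the shape of $F_k^{\eps,\delta}$.
Penn, Sadowski and Webb \cite{PSW} found Kanade-Russell series
among the graded dimensions of principal subspaces.
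The reversed coupling $\sum N_iM_{k+1-i}$ is the one in the formula of
Feigin, Jimbo, Miwa, Mukhin and Takeyama for $(k,3)$-admissible configurations \cite{FJMMT},
where $k$ is the level.
The numerators of our products are those of the $A_2$ identities in \cite{ASW},
but the denominator $(q;q)_\infty(q^3;q^3)_\infty$ and the series are different.
The proofs of the case $k=1$ in \cite{Mizuno, Xia} follow other routes.

Theorem \ref{thmMain} is the analog of Andrews' analytic identities.
We do not have an analog of Gordon's partition theorem \cite{Gordon}.
The weight in Corollary \ref{corPtn} has a correction term,
which for $k=1$ is absorbed by the forward moves in \cite{K-KR}.
It would be desirable to absorb it for all $k$,
and obtain two-colored partitions with local difference conditions.

Up to order, there are $\binom{k+2}{2}$ triples $(a,b,c)$ with sum $3k+6$
and distinct residues modulo three.
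For $k = 1$, they are the three in \eqref{eqMain1}-\eqref{eqMain3}.
For larger $k$, is there an evidently positive series for every $\Pi(a,b,c)$?

Our theorem does not cover the two asymmetric identities modulo 9,
and we do not know whether they belong to infinite families.

\end{document}
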